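\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\var}{\varepsilon}
\begin{document}
\parskip=6pt
\title{\bf A Maximum Principle for Poincar\'e Metrics, through Jet Differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Poincar\'e metric on the analytic continuation of a germ of a curve is an upper envelope of algebraic jet differentials. This holds in every polynomially convex set and, with an arbitrarily small positive twist, in every projective manifold. Hence the metric obeys a maximum principle in any holomorphic family of germs. We also show that the base locus of jet differentials of small twist consists precisely of rational curves.
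\end{abstract}

\section{Introduction}

Let $f_\xi$ be a holomorphic family of germs of smooth curves in a complex manifold $X$. Continue each germ as far as it goes, and let $\lambda(\xi)$ be the length of $f_\xi'(0)$ in the Poincar\'e metric of the resulting Riemann surface. These surfaces may have infinite genus and dense image, and their topology may jump with $\xi$. We prove that nevertheless, if $X$ is projective or Stein, $\log\lambda$ is plurisubharmonic up to a pluripolar set. Lempert's maximum principle \cite{L2} compares two metrics, one of which must be a regular metric on a locally trivial bundle, and he proposes to reach more singular objects by approximation. For Poincar\'e metrics an approximation exists, and it is algebraic.

Our main result is Theorem 2.2, on projective manifolds. Its affine consequence can be stated at once. An \emph{arc} is a formal curve $f(t)$ with $f'(0)\ne0$. An (invariant) \emph{jet differential} of weight $q$ is a polynomial $P(f)$ in $f',f'',\dots$, with coefficients holomorphic in $f$, such that $P(f\circ\phi)=(\phi')^qP(f)\circ\phi$ for all reparametrizations $\phi$. Let $\bD\subset\bC$ be the unit disc.

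\begin{theorem}
Let $K\subset\bC^n$ be compact and polynomially convex, and $f$ an arc with $f(0)\in K$. Let $r(f)$ be the supremum of $|\phi'(0)|$ over formal series $\phi$, $\phi(0)=0$, for which $f\circ\phi$ is a holomorphic map $\bD\to K$. Then
\[
1/r(f)=\sup|P(f)(0)|^{1/q},
\]
where $P$ runs over jet differentials of any weight $q\ge1$, with polynomial coefficients, such that $|P(g)(0)|\le1$ for all holomorphic $g:\bD\to K$.
\end{theorem}

The inequality $\ge$ is immediate. For $q=1$ it is the reason why the Kobayashi metric dominates the Carath\'eodory metric. Lempert \cite{L1} proved that these two metrics agree on convex domains, while in general they differ. Theorem 1.1 says that higher derivatives restore the equality, without convexity, and along all curves rather than just the extremal ones.

On a projective manifold, Ahlfors' form of Schwarz's lemma \cite{A} shows that jet differentials with values in a negative line bundle vanish along entire curves \cite{GG,D}. The converse fails: on compact quotients of symmetric domains of rank $>1$, such differentials vanish along curves through every point \cite{DR}. Theorem 2.2 shows that a converse holds, with exact constants, if one allows a small positive line bundle and measures size instead of vanishing. The vanishing that remains is due to rational curves alone (Theorem 2.4). Jet differentials with no zero on arcs were known on special manifolds, notably general hypersurfaces of high degree \cite{Bro,De}. Plurisubharmonic variation of the Poincar\'e metric was known for Stein families of Riemann surfaces, by work of Yamaguchi and Kizuka \cite{Ya,K}, and for foliations of compact K\"ahler manifolds, by Brunella \cite{Bru}. In our result no foliation or total space is given.

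Several ideas in the proof have predecessors. Wronskians are a standard source of jet differentials \cite{Bro}. Leading coefficients of sections along a curve were related to capacities by Bost and Chambert-Loir \cite{BC}, and to envelopes by Witt Nystr\"om \cite{W}. Our gluing near a curve resembles that in \cite{CGZ}, and the repeated improvement of a metric recalls Tsuji's iteration \cite{Ts}. The main new point is that Wronskians force the envelope of jet differentials to be a supersolution of Liouville's equation.

\section{Metrics on Arcs and on Their Continuations}

The germs of irreducible analytic curves in $X$, or branches, form a complex curve with many components; normalizations serve as charts. The component $S$ containing a convergent arc $f$ is the \emph{Riemann surface of the arc}, and we again write $f:S\to X$ for the natural map. A point of $S$ is \emph{regular} if $df\ne0$ there. With a local coordinate, such a point is an arc. Any nonconstant holomorphic map of a connected Riemann surface to $X$ that has a branch in $S$ lifts to $S$. In particular, if an open subset of $S$ is a punctured disc, and $f$ extends over the puncture, then the puncture is a point of $S$.

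We write conformal metrics on $S$ as $e^{U}|dt|$ and call $U$ a \emph{potential}. With $\Delta=4\partial^2/\partial t\partial\bar t$, Poincar\'e metrics satisfy $\Delta U=e^{2U}$. For a convergent arc let $\lambda$ be the Poincar\'e length of $\partial/\partial t$ on $S$, with $\lambda=0$ if $S$ is not covered by $\bD$. Thus $\lambda=0$ means that the arc lies on an entire curve.

From now on $X$ is projective and $A$ is an ample $\mathbb Q$-line bundle, with a smooth hermitian metric $e^{-\varphi}|\cdot|$ of positive curvature. Choose $h$ so that $H=A^h$ embeds $X$ in $\bP^n$ and the image contains no lines. On $S$ put $\omega=\Delta(\varphi\circ f)$, and measure vectors in $X$ so that $|f'|^2=\omega$. A potential $U$ is \emph{$\omega$-subharmonic} if $U+\varphi\circ f$ is subharmonic. It is a \emph{subsolution} if moreover, in the sense of distributions,
\begin{equation}
\Delta U+\omega\ge e^{2U}.
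\end{equation}
A \emph{solution} is a smooth potential for which equality holds.

\begin{lemma}
On $S$ there is a largest subsolution $v=v_A$. It is a solution or $\equiv-\infty$.
\end{lemma}

\begin{proof}
Let $S$ be compact, of genus $g$. If $2g-2+\deg f^*A\le0$, integration shows that only $-\infty$ satisfies (2.1). Otherwise there is a solution, by the one dimensional case of the Aubin--Yau theorem. Now let $S$ be noncompact and $D\Subset S$ a smoothly bounded domain, with Poincar\'e metric $\lambda_D$. Between the subsolution $\log\lambda_D$ and the supersolution $\log\lambda_D+C$ there is a solution $v_D$, and its metric is complete. By the maximum principle all these solutions dominate the subsolutions on $S$, and $v_D$ decreases as $D$ exhausts $S$. The limit is $-\infty$ or, by elliptic regularity, a solution.
\end{proof}

This defines $v$ on convergent arcs. On divergent arcs we put $v=+\infty$. For rational $\var\downarrow0$ the potentials $v_{\var A}$ decrease, and they dominate $\log\lambda$. Their limit satisfies $\Delta U\ge e^{2U}$, so by Ahlfors' lemma
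\begin{equation}
v_{\var A}\downarrow\log\lambda.
\end{equation}

Jet differentials of weight $q$ form a vector bundle $E_q\to X$ of finite rank \cite{D}, with $E_0=\cO$. We say that $P\in H^0(X,E_q\otimes H^a)$ has \emph{bidegree} $(q,a)$ and, if $q\ge1$, \emph{twist} $ha/q$. It defines a potential
\[
u_P=\frac1q\log|P(f)|,\qquad\Delta u_P+\frac{ha}q\,\omega\ge0,
\]
where the norm uses the metric of $A$. Call $P$ \emph{admissible} if it has twist $1$ and $u_P\le v$ on all arcs. Set
\[
W=\sup\{u_P: P\text{ admissible}\}.
\]

\begin{theorem}
For every projective $X$ and every $A$ as above, $W=v$ on all arcs.
\end{theorem}

By (2.2), the Poincar\'e metric of every arc can therefore be read off from algebraic jet differentials. In particular, an arc lies on an entire curve exactly when its $W$, formed with $\var A$, tends to $-\infty$ as $\var\to0$.

\begin{corollary}
Let $X$ be projective or Stein, and $T$ a connected complex manifold. Suppose $(\xi,t)\mapsto f_\xi(t)\in X$ is holomorphic near $T\times\{0\}$, with $f'_\xi(0)\ne0$. Then there is a function $\Lambda\ge\log\lambda(f_\xi)$, plurisubharmonic or $\equiv-\infty$, with equality off a pluripolar set. Consequently, either all $f_\xi$ lie on entire curves, or those that do form a pluripolar subset of $T$.
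\end{corollary}

Call a rational curve $C\subset X$ \emph{exceptional} if $\deg_AC\le2$.

\begin{theorem}
All jet differentials of twist $<1$ vanish at an arc if and only if the arc lies on an exceptional curve. If there are no exceptional curves, then for some bidegree of twist $<1$ no arc is a common zero.
\end{theorem}

Thus $X$ contains no rational curve if and only if, for every $\var>0$, the jet differentials of some bidegree with twist $<\var$ have no common zero on arcs.

\section{A Supply of Jet Differentials}

If $P_0,\dots,P_{m-1}$ have bidegree $(q,a)$, their Wronskian
\[
\det\Big(\frac1{i!}\frac{d^i}{dt^i}P_j(f)\Big)_{0\le i,j<m}
\]
has bidegree $(mq+\binom m2,ma)$. Indeed, multiplying the $P_j(f)$ by a common function multiplies it by the $m$th power of that function, and a reparametrization contributes the further factor $(\phi')^{m(m-1)/2}$. If $P_j(f)=c_jt^j+\dots$, the value of the Wronskian at $0$ is $\prod c_j$.

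\begin{proof}[Proof of Theorem 2.4]
On the normalization of an exceptional curve, a jet differential of twist $<1$ is a section of a line bundle of negative degree, so it vanishes. Consider an arc $f$ on no such curve, and let $Y$ be its Zariski closure.

Suppose first that $\dim Y\ge2$, or that $Y$ is a rational curve; in the latter case $\deg_HY>2h$. The growth of the Hilbert function of $Y$ gives a form of some degree $a_0$ that vanishes along $f$ to a finite order $e_0>2ha_0$. There are also linear forms of orders $0$ and $1$. Taking products, forms of large degree $a$ realize all orders $<m$, where $m/a\to e_0/a_0$. The corresponding Wronskian is nonzero at the arc, and its twist $2ha/(m-1)$ is eventually $<1$.

Suppose next that $Y$ is a curve whose normalization $S$ has genus $g\ge1$, and let $p\in S$ be the arc. Consider spaces $\cL$ of jet differentials of one bidegree $(q,a)$ whose restriction to $S$ has no base point at $p$, and maps $S$ birationally, and immersively at $p$. Let $M$ be the moving part of the restriction and $D=\deg M$. Linear forms are an example, with $(q,a,D)=(0,1,d)$, $d=\deg_HY$.

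Let $Z$ be the conductor divisor of the image of $S$. For large $l$, the restriction of $\cL^l$, with its fixed part removed, contains $H^0(S,lM-Z)$. Put $m=lD-\deg Z-2g$. By Riemann--Roch, $lM-Z$ generates $(m-1)$-jets everywhere. So Wronskians of $m$ of its sections generate the bundle $m(lM-Z)+\binom m2K_S$, whose degree is $\ge m^2$. Moreover, $\cL^l$ realizes all orders $<m$ at $p$: those below the multiplicity of $Z$ come from products, the others from $lM-Z$. Hence the products of linear forms with Wronskians of $m$ elements of $\cL^l$ span a space of the same kind as $\cL$, with
\[
q'=mlq+\tbinom m2,\qquad a'=mla+1,\qquad D'\ge m^2.
\]
As $l\to\infty$, we have $q'/a'\to q/a+D/2a$ and $\liminf D'/a'\ge D/a$. Repeating the construction, we can raise $q/a$ by nearly $d/2$ as often as we like. This proves the first assertion.

Up to reparametrization, arcs are covered by finitely many affine charts, each defined by countably many polynomial equations in countably many Taylor coefficients. The Nullstellensatz holds in this setting over $\bC$ \cite{La}. So if the jet differentials of twist $<1$ have no common zero, finitely many of them have none. Taking powers and multiplying by forms gives them a common bidegree.
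\end{proof}

\noindent{\bf A reference metric.}
Fix finitely many coordinate balls $B_i\subset X$, relatively compact in their charts, such that the $\frac14B_i$ cover $X$. Let $\chi_i$ be a partition of unity subordinate to the $\frac14B_i$. On any $S$, let $\lambda_i$ be the Poincar\'e metric of $f^{-1}(B_i)$, and put
\[
\bar v=\sum(\chi_i\circ f)\log\lambda_i,\qquad\bar\lambda=e^{\bar v}.
\]
Until the end of Lemma 3.1, constants do not depend on $S$ unless they refer to a specific point.

By Schwarz's lemma $|f'|\le C\lambda_i$, and a $\lambda_i$-disc of small fixed radius about a point of $f^{-1}(\frac34B_i)$ has small image in $X$. So on $f^{-1}(\frac34B_i\cap\frac34B_j)$ the function $\log(\lambda_i/\lambda_j)$ is bounded. By interior estimates on the universal cover, so is its hyperbolic gradient. Therefore $\bar\lambda$ is comparable to $\lambda_i$ on $f^{-1}(\frac34B_i)$, it is complete, and
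\begin{equation}
|f'|\le C\bar\lambda,\qquad c\bar\lambda^2-C\omega\le\Delta\bar v\le C\bar\lambda^2,\qquad v\le\bar v+C.
\end{equation}
The last inequality is Ahlfors' lemma, applied to $v+\varphi$ on $f^{-1}(B_i)$ with a bounded $\varphi\le0$. Since $\bar\lambda$ is complete with curvature bounded below, $S$ has a smooth exhaustion function $b\ge0$ whose gradient and Laplacian are bounded in this metric \cite[Theorem I.4.2]{SY}.

Cauchy's estimates give $u_P\le\bar v+C_P$ for any $P$. If $P$ has twist $<1$ and $\var>0$ is small, (3.1) shows that $(1-\var)u_P+\var\bar v$ minus a large constant is a subsolution. Hence on all convergent arcs
\begin{equation}
(1-\var)u_P+\var\bar v\le v+C,\qquad u_P\le v+C'.
\end{equation}
So a small multiple of a suitable power of $P$, times a form that raises the twist to $1$, is admissible.

Let $x,y$ be any two of the ratios $z_\alpha/z_0$ of homogeneous coordinates; we allow $y=x$, and any coordinate may play the role of $z_0$. Put
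\[
b_j=\frac1{j!}\frac{d^jy}{dx^j},\qquad Q_j=z_0^{4j}(x')^{2j}b_j,\qquad j\ge1.
\]
By induction $(x')^{2j}b_j$ is a polynomial of degree $j+1$ and weight $2j$ in the derivatives of $x,y$. Its pole along $z_0=0$ has order $\le3j+1$, so $Q_j$ is a jet differential of bidegree $(2j,4j)$. Let $w_k$ be the maximum of $u_{Q_j}$ over $j\le k$ and all choices of coordinates, and $w=\sup w_k$. Note that $w_1=\log|f'|+O(1)$.

\begin{lemma}
On divergent arcs $w=\infty$, and on convergent ones
\[
\tfrac12(\bar v+\log|f'|)-C\le w\le\bar v+C.
\]
Near a nonregular point $t=0$ of $S$, for large $k$, $w_k-\log|f'|\ge c\log(1/|t|)-C$.
\end{lemma}

\begin{proof}
Suppose $|x|,|y|\le1$ on $\bD$. By Rouch\'e's theorem $x$ has a local inverse on a disc of radius $c|x'(0)|^2$, so $|x'(0)|^{2j}|b_j|\le C^j$. Now normalize a $\lambda_i$-disc of small fixed radius to be $\bD$, and lift $f$ to a map $\bD\to\bC^{n+1}$ of norm comparable to $1$. If $|z_0(0)|=\delta>0$, then $|x|,|y|\le C/\delta$ for $|t|<c\delta$. Rescaling gives $|x'(0)|^{2j}|b_j|\le C^j\delta^{-3j-1}$, whence $w\le\bar v+C$.

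For the lower bound, choose $z_0$ of largest modulus and $x$ with largest derivative, and let $\beta=\sup_{j,y}|b_j|^{1/j}\ge1$. Then $w\ge\log|f'|+\frac12\log\beta-C$. If $\beta<\infty$, the arc converges for $|x-x(0)|<c/\beta$ and stays near $f(0)$ there. Hence $\bar\lambda\le C\beta|f'|$.

Finally, at a nonregular point choose $z_0\ne0$ and $x$ such that $dx$ has least vanishing order. The Puiseux series of some $y$ has a fractional exponent, so some $b_j$ has a pole.
\end{proof}

An \emph{algebraic potential} is one of the form
\[
u=\frac1q\log\|(P_0(f),\dots,P_N(f))\|,
\]
where the $P_i$ have weight $q$ and twist $1$, and $\|\ \|$ is any norm on $\bC^{N+1}$, combined with the metric of $A$. We call it admissible if $u\le v$ on all arcs. By using injective tensor norms and maxima of norms, we see that admissible potentials are closed under maxima and rational convex combinations. By Hahn--Banach their supremum is $W$.

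Fix an arc on no exceptional curve. Theorem 2.4 gives a $P_*$ of twist $<1$ that is nonzero at this arc; write $u_*=u_{P_*}$. Choose coordinates so that $Q=z_0^4(x')^2$ is also nonzero there, and let $w_0=u_Q\le w_1$. For small rational $\var_0>0$, the potentials $(1-\var_0)u_*+\var_0w_k$ have a common twist $1-\delta<1$. By (3.2) and Lemma 3.1, with one $C$ for all $k\ge0$,
\begin{equation}
R_k=(1-\var_0)u_*+\var_0w_k+\frac\delta{2h}\log\sum|z_\alpha|^2-C
\end{equation}
is admissible. It satisfies $\Delta R_k+\omega\ge c\omega$.

Letting $k\to\infty$, we get $W=\infty$ on divergent arcs. On exceptional curves $W=v=-\infty$. So Theorem 2.2 remains to be proved only on surfaces $S$ that do not normalize an exceptional curve, and in the next two sections $S$ is such a surface. On its regular part $W$ is finite and lower semicontinuous, and $W\le v$.

\section{The Size of Wronskians}

Call a potential $U$ on $S$ a \emph{minorant} if it is $\omega$-subharmonic and $U\le W$ at regular points. Below, $t$ is a coordinate centered at a regular point $p$. Coefficients of $P(f)$ are taken in a frame of $A$ that has length $1$ at $p$. For $s\ge0$ put
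\begin{equation}
\kappa(s)=\log\Big(1+\frac s2\Big)-\frac s2\log\frac{4s}{2+s}=\frac s2\log\frac e{2s}+O(s^2),\qquad\kappa(0)=0.
\end{equation}

\begin{lemma}
If $P$ is admissible of weight $q$, and $P(f)=ct^j+O(t^{j+1})$, then with $s=j/q$
\[
q^{-1}\log|c|\le(1+s)v(p)+\kappa(s).
\]
\end{lemma}

\begin{proof}
Assume $c\ne0$ and $j>0$. If $S$ is noncompact, it suffices to prove the estimate with the solutions $v_D$ of Lemma 2.1 in place of $v$. So we may assume that $e^v|dt|$ is complete. Its curvature is $-1+\omega e^{-2v}\ge-1$. The function $\psi=u_P-v$ is $\le0$, and its Laplacian in this metric is $\ge-1$.

Let $\rho=\tanh(\operatorname{dist}(p,\cdot)/2)$ and $\rho_0^2=s/(2+s)$. The function
\[
\Psi=s\log\frac\rho{\rho_0}+\log\frac{1-\rho^2}{1-\rho_0^2}
\]
increases with $\rho$ up to $\rho_0$, and in the hyperbolic plane its Laplacian is $-1$. By Laplacian comparison, $\psi-\Psi$ is subharmonic on $\{0<\rho<\rho_0\}$. It is bounded above near $p$, and $\le0$ where $\rho=\rho_0$.

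The set $\{\rho=\rho_0\}$ is not empty. Otherwise $S$ would be compact, of area $<2\pi s$ by volume comparison, whereas the degree $q\,\mathrm{area}(S)/2\pi$ of $P(f)$ is at least $j$. Therefore $\psi\le\Psi$ near $p$. Since $\rho\sim e^{v(p)}|t|/2$, the estimate follows.
\end{proof}

\begin{lemma}
Let $U$ be a minorant with $U=s\log|t|+a+o(1)$ at $p$, where $s>0$. For any $\eta>0$ there is an admissible $P$, of some weight $q$, with $P(f)=ct^e+O(t^{e+1})$ and
\[
|e/q-s|<\eta,\qquad q^{-1}\log|c|>a-\eta.
\]
\end{lemma}

\begin{proof}
We may change $s$ and $a$ by arbitrarily small amounts in the course of the proof. Take $Q$ and $R_k$ as in (3.3), for the arc $p$. The zeros of $Q$ on $S$ are isolated and include all nonregular points. If $S$ is compact there is at least one zero, because $X$ contains no lines.

\emph{Step 1. We replace $U$ by a minorant $U'$ such that, for some admissible $\hat u$ finite at $p$, we have $U'\le\hat u$, with equality off a compact set $K'\subset\{Q\ne0\}$.}

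Fix a small rational $\var>0$ and put $U^\var=(1-\var)U+\var R_0-\var$. Choose a small closed disc $D_0$ about $p$, and then $M$ so large that $v-M<U^\var$ near $\partial D_0$. For an admissible $u$ and an integer $k$, both to be chosen, let
\[
u^0=(1-\var)u+\var R_0,\qquad u^1=(1-\var)u+\var R_k-M,\qquad\hat u=\max(u^0,u^1).
\]
The difference $h_k=u^1-u^0=\var\var_0(w_k-w_0)-M$ does not depend on $u$. It increases with $k$, and for large $k$ it tends to $+\infty$ logarithmically at any given zero of $Q$.

Using the exhaustion $b$, choose a smooth $\chi:S\to[-M,0]$ of compact support, equal to $-M$ near $D_0$, with $|\Delta\chi|/\bar\lambda^2$ very small. Where $\sup_kh_k\le1$, Lemma 3.1 bounds $\bar\lambda/|f'|$. So we can arrange that $|\Delta\chi|<c\var\omega$ at such points, where $c$ is the constant in $\Delta R_0+\omega\ge c\omega$. Let $K$ be a compact neighborhood of $\operatorname{supp}\chi$. By compactness we can fix $k$ so that $h_k>0$ on $K\cap\{|\Delta\chi|\ge c\var\omega\}$, and so that $h_k$ has a logarithmic pole at each zero of $Q$ in $K$.

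Next we choose $u$, finite at $p$, so that $U^\var\le\hat u$ on $K$. It suffices that
\begin{equation}
(1-\var)(U-u)-\var\le\max(0,h_k).
\end{equation}
At a zero of $Q$, with local coordinate $t_1$, let $\nu$ be the infimum of the Lelong numbers of admissible potentials. These potentials are $\omega$-subharmonic and $\le v$, so $U\le W\le\nu\log|t_1|+C$ nearby. Thus any admissible $u$ with Lelong number close enough to $\nu$ satisfies (4.2) near this zero. On the rest of $K$ we use that $U\le W$ and that $U$ is upper semicontinuous. The maximum of finitely many admissible potentials then satisfies (4.2) on all of $K$.

Now define
\[
U'=\begin{cases}U^\var&\text{on }D_0,\\ \max(U^\var,\,u^0+\chi,\,u^1)&\text{on }K\setminus D_0,\\ \hat u&\text{off }K.\end{cases}
\]
Near $\partial D_0$ the first entry of the maximum is the largest. The second entry is $\omega$-subharmonic where $|\Delta\chi|<c\var\omega$, and near all other points it is dominated by the third. So $U'$ is $\omega$-subharmonic. Also $U'\le\hat u$, with equality off $\operatorname{supp}\chi$ and near the zeros of $Q$. This completes Step 1.

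Write $\hat u=q^{-1}\log\|(P_0,\dots,P_N)\|$, and let $\Phi:S\to\bP^N$ be the map defined by the $P_i$. We may assume that $N\ge2$ and that $\Phi$ embeds a neighborhood $\Sigma\Subset\{Q\ne0\}$ of $K'$. Indeed, the functions $x,y,b_j$ separate the points of $\{Q\ne0\}$, and $x$ is a local coordinate there, so finitely many of them embed $\overline\Sigma$. They are ratios of jet differentials of one bidegree, the denominator being nonzero on $\{Q\ne0\}$. Multiplying these by a high power of $P_*$ and using (3.2), we get an admissible potential $R'$, finite at $p$, whose map embeds $\overline\Sigma$. Replace $\hat u$ and $U'$ by their convex combinations with $R'$, giving $R'$ a tiny coefficient.

\emph{Step 2. We pass to $\bP^N$.}

The norm defines a continuous semipositive metric $e^{-g}|\cdot|$ on $\cO(1)$. The function $\psi=q(U'-\hat u)\le0$ vanishes off $K'$. The sum $\psi+g\circ\Phi$ is subharmonic; being bounded above, it extends over the common zeros of the $P_i$. At $p$ we have $\psi=\sigma\log|t|+\alpha+o(1)$, where $\sigma,\alpha$ are as close as we like to $qs$ and $q(a-\hat u(p))$ relative to $q$.

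It suffices to find a homogeneous polynomial $F$, of some degree $d$, with $|F|\le\|\cdot\|^d$, whose order along $\Sigma$ at $p$ is nearly $d\sigma$, and whose leading coefficient has norm at least $e^{d(\alpha-o(1))}$. Then $P=F(P_0,\dots,P_N)$ will do. Mix $g$ with a little of a Fubini--Study potential $\le g$, and scale $\psi$ accordingly. Thus we may assume that $g$ is strictly plurisubharmonic.

Since $\Sigma$ is Stein, after shrinking it we can identify a neighborhood of $\Phi(\Sigma)$ with a tube $\Sigma\times\{\zeta\in\bC^{N-1}:|\zeta|<\rho\}$ (Siu and Docquier--Grauert, see \cite[Chapter 3]{F}). Trivialize $\cO(1)$ on it so that $g(p,0)=0$. Let $\beta:\Sigma\to[-1,0]$ be smooth, of compact support, and $-1$ near $K'$. Make the following choices in turn:
\begin{itemize}
\item $\eta_1>0$ so small that $g+3\eta_1\beta$ is plurisubharmonic;
\item $\rho$ so small that $|g(\cdot,\zeta)-g(\cdot,0)|<\eta_1$;
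\item $\ell(\zeta)\le0$, smooth for $\zeta\ne0$, equal to $\log|\zeta|$ near $0$ and to $0$ for $|\zeta|\ge\rho/2$;
\item $\var_1>0$ so small that $g+\var_1\ell$ is plurisubharmonic.
\end{itemize}
On the tube put
\[
\Psi=\max\big(\psi+g(\cdot,0)-\eta_1,\ \ g+\var_1\ell,\ \ g+3\eta_1\beta\big),
\]
omitting the last entry where $\beta=-1$. This is consistent, since over $\{\beta=-1\}\setminus K'$ the first entry exceeds the last. We have $\Psi\le g$, with equality near the boundary of the tube. Extended by $g$, $\Psi$ defines a semipositive singular metric on $\cO(1)$. Near $(p,0)$,
\begin{equation}
\Psi=\max(\sigma\log|t|,\var_1\log|\zeta|)+O(1),\qquad\Psi\ge\sigma\log|t|+\alpha-2\eta_1.
\end{equation}

For large $d$, let $e$ be the largest integer with $(e+1)/\sigma+(N-1)/\var_1\le d$. Thus $e=d\sigma+O(1)$. Let $\vartheta$ be a cutoff function, equal to $1$ near $(p,0)$ and supported where (4.3) holds. Then, with constants independent of $d$,
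\[
|t^e\bar\partial\vartheta|\,e^{-d\Psi},\quad|t^e\vartheta|\,e^{-dg}\ \le\ Ce^{d(2\eta_1-\alpha)}.
\]
The canonical bundle of $\bP^N$ is negative, so H\"ormander's $L^2$ estimate gives a section $G$ of $\cO(d)$ with
\[
\bar\partial G=t^e\bar\partial\vartheta,\qquad\int|G|^2e^{-2d\Psi}\le Ce^{2d(2\eta_1-\alpha)}.
\]
Near $(p,0)$, $G$ is holomorphic. By (4.3), each monomial in its Taylor series is square integrable against $e^{-2d\Psi}$, whereas $1,t,\dots,t^e$ are not. Hence the holomorphic section $F=t^e\vartheta-G$ equals $t^e+O(t^{e+1})$ on $\Sigma$. Since $\Psi\le g$, the mean value inequality and the continuity of $g$ give $|F|e^{-dg}\le Ce^{d(3\eta_1-\alpha)}$. Dividing $F$ by this bound finishes the proof.
\end{proof}

\begin{lemma}
Let $a$ be continuous on $[0,\tau]$. Suppose that for each $s\in(0,\tau]$ there is a minorant equal to $s\log|t|+a(s)+o(1)$ at $p$. Then
\[
\int_0^\tau a(s)\,ds\le\int_0^\tau\big((1+s)W(p)+\kappa(s)\big)\,ds.
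\]
\end{lemma}

\begin{proof}
Products of admissible jet differentials are admissible. By (3.2) there are admissible $T_0,T_1$, of a common weight $q_*$, that vanish at $p$ to orders $0$ and $1$. Let $\eta<1/q_*$ be small. Lemma 4.2 gives finitely many admissible $P^{(i)}$, of weights $q_i\in q_*\mathbb N$ and orders $e_i$, with the following property. For each $s\in[\eta,\tau-\eta]$, some $e_i/q_i$ lies between $(1+\eta^2)s$ and $(1+2\eta^2)s$, and the leading coefficient of this $P^{(i)}$ has modulus $\ge e^{q_i(a(s)-o(1))}$. Here $o(1)\to0$ as $\eta\to0$, uniformly in $s$.

Let $q$ be a large multiple of $q_*$ and $m=\lfloor(\tau-\eta)q\rfloor$. For each $j<m$ we form an admissible $P_j$ of weight $q$, with $P_j(f)=c_jt^j+\dots$. If $j<\eta q$, use a monomial in $T_0,T_1$; then $q^{-1}\log|c_j|\ge-C$. Otherwise take the $P^{(i)}$ belonging to $s=j/q$, raise it to the power $\lfloor j/e_i\rfloor$, and complete the order and the weight with factors $T_1$ and $T_0$. These factors account for a fraction $O(\eta^2)$ of the weight, so $q^{-1}\log|c_j|\ge a(j/q)-o(1)$.

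Let $V$ be the Wronskian of the $P_j$. It has weight $q'=\sum_{j<m}(q+j)$, and its value at $p$ is $\prod c_j$. At an arbitrary convergent arc, a unitary change of the $P_j$ makes the $j$th of them vanish to order $\ge j$. The new jet differentials are admissible after division by $\sqrt m$. So Lemma 4.1 gives
\[
\log|V|\le q'v+q\sum_{j<m}\kappa(j/q)+\frac m2\log m.
\]
(On exceptional curves all $P_j$ vanish.)

The twist of $V$ is $<1$. Since $A$ is positively curved, $H^l$ has sections of norm $\le1$ whose norm at $f(p)$ is $e^{-o(l)}$ \cite{Ti}. Multiplying high powers of $V$ by these, we restore twist $1$ and obtain
\[
q'W(p)\ge\sum_{j<m}\log|c_j|-q\sum_{j<m}\kappa(j/q)-\frac m2\log m.
\]
Divide by $q^2$, and let $q\to\infty$ and then $\eta\to0$.
\end{proof}

\section{The proof of Theorem 2.2}

We first show that $W$ is a supersolution.

\begin{lemma}
If $U$ is a smooth potential near a regular point $p$, and $W-U$ has a local minimum at $p$, then $\Delta U+\omega\le e^{2W}$ at $p$.
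\end{lemma}

\begin{proof}
Suppose $\Delta U+\omega>\mu>0$ at $p$. Add a constant to $U$ and subtract $|t|^4$. We may then assume that $U(p)=W(p)$ and that, on a small closed disc $D$, we have $U\le W$ and $\Delta U+\omega>\mu$, with $U\le W-3\delta$ on $\partial D$ for some $\delta>0$. By compactness there is an admissible $u$ with $u>U+2\delta$ on $\partial D$. Let $\tilde U=\max(U,u-\delta)$ on $D$, and $\tilde U=u-\delta$ elsewhere. This is a minorant. It equals $U$ near $p$, because $u(p)\le W(p)$.

For small $s>0$ put $r^2=2s/\mu$ and
\[
\phi_s=s\log\frac{|t|}r-\frac\mu4(|t|^2-r^2)\quad\text{if }|t|\le r,\qquad\phi_s=0\quad\text{elsewhere}.
\]
Then $\phi_s\le0$, it is $C^1$ away from $p$, and $\Delta\phi_s\ge-\mu$. So $\tilde U+\phi_s$ is a minorant. Lemma 4.3 applies with $a(s)=W(p)+\frac s2\log\frac{e\mu}{2s}$. By (4.1) it gives
\[
\frac{\tau^2}4\log\mu\le\frac{\tau^2}2W(p)+O(\tau^3).
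\]
Letting $\tau\to0$, we get $\mu\le e^{2W(p)}$.
\end{proof}

To compare $W$ with $v$ we still need to control $W$ at infinity and at nonregular points. For this we use Lemma 4.3 with $\tau$ of a definite size.

Fix a small $\delta_0$. Call $p\in S$ \emph{thick} if, for some $i$, $f(p)\in\frac12B_i$ and the injectivity radius of $\lambda_i$ at $p$ is $\ge\delta_0$.

\begin{lemma}
{\rm(a)} Every point of $S$ that is not thick lies in a relatively compact open set whose boundary consists of thick points.

{\rm(b)} For every $p\in S$ there is a function $\phi\le0$ on $S$, with $\phi=\log|t|+\gamma(p)+o(1)$ at $p$ and $\Delta\phi\ge-C\bar\lambda^2$, where $C$ is independent of $p$. One can arrange that $\gamma-v$ is bounded below on compact sets, and also on the set of all thick points.
\end{lemma}

\begin{proof}
(a) Let $f(p)\in\frac14B_i$. Let $\cN$ be the component containing $p$ of the set where $\lambda_i$ has injectivity radius $<\delta_0$. By the collar lemma $\cN$ is a cusp or a relatively compact annulus. In a cusp, the bounded map $f$ would extend over the puncture, with value in $B_i$ by the maximum principle. The puncture would then be a point of $f^{-1}(B_i)$, which is absurd. So $\cN$ is an annulus. Within its collar it is flanked by two annuli whose moduli tend to $\infty$ as $\delta_0\to0$. Laurent expansion shows that $f$ oscillates little on $\overline\cN$. For small $\delta_0$ we get $f(\overline\cN)\subset\frac12B_i$, so $\partial\cN$ is thick.

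(b) A thick point is the center of an embedded coordinate disc $|t|<1$ on which $\bar\lambda$ lies between two fixed positive constants. Take for $\phi$ a fixed cutoff of $\log|t|$. Then $\gamma=0\ge v(p)-C$ by (3.1).

For any other $p$, let $f(p)\in\frac14B_i$, and let $z$ be the coordinate that makes $B_i$ the unit ball. Let $\Omega$ be the component of $p$ in $f^{-1}(B_i)$, and $G\ge0$ its Green function with pole $p$. Then $G\le\log(2/|z-z(p)|)$, so $G<3$ where $|z|\ge1/2$. Fix a smooth $\chi(z)\le0$, equal to $0$ for $|z|\le0.6$ and to $-4$ for $|z|\ge0.9$. Put $\phi=\chi-G$ on $\Omega\cap\{|z|\le1/2\}$, $\phi=\max(\chi-G,-3)$ on the rest of $\Omega$, and $\phi=-3$ off $\Omega$. Then $\Delta\phi\ge-C\omega$. Here $e^\gamma|dt|$ is the capacity metric of $\Omega$, which is continuous and positive. So $\gamma-v$ is bounded below on compact sets.
\end{proof}

Now fix a regular point $p_0$, and take $u_*$ as in (3.3) for this arc. By (3.3) and Lemma 3.1, for a suitable $C$,
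\[
U_*=(1-\var_0)u_*+\frac{\var_0}2(\bar v+\log|f'|)-C
\]
satisfies $U_*\le W\le v$. The metric on $X$ has bounded curvature, so $\Delta\log|f'|\ge-C\omega$. Taking $\var_0$ small, we get from (3.1) that $\Delta U_*+\omega\ge c_0\bar\lambda^2$ with $c_0>0$. The potential $U_*$ is smooth off a discrete set $Z$, at whose points it tends to $-\infty$. This set contains the nonregular points, but not $p_0$. For $0\le\theta<1$ let
\begin{equation}
U_\theta=\theta v+(1-\theta)U_*\le v,\qquad\Delta U_\theta+\omega\ge\theta e^{2v}+(1-\theta)c_0\bar\lambda^2.
\end{equation}
Note that $U_\theta$ increases with $\theta$. We claim that for each $\theta<1$ there is a constant $C_\theta$ such that
\begin{equation}
W\ge U_\theta-C_\theta\quad\text{on }S\setminus Z.
\end{equation}

This holds for $\theta=0$. Suppose it holds for some $\theta$. By (5.1) and Lemma 5.2(b), $U_\theta-C_\theta+s\phi$ is a minorant for $s\le\tau=c_1(1-\theta)$, where $c_1>0$ depends neither on $\theta$ nor on the pole $p$. For $p\notin Z$, Lemma 4.3 gives
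\[
(1+\tau/2)\,W(p)\ge U_\theta(p)+\frac\tau2\gamma(p)-C,
\]
with $C$ independent of $p$. Define $\theta'$ by $1-\theta'=(1-\theta)/(1+\tau/2)$. Then $W-U_{\theta'}$ is bounded below on the thick part of $S\setminus Z$, and on each relatively compact part.

Let $\theta''=(\theta+\theta')/2$. The function $W-U_{\theta''}\ge W-U_{\theta'}$ is lower semicontinuous off $Z$, and tends to $+\infty$ at $Z$. If $\cN$ is as in Lemma 5.2(a), this function therefore attains its minimum over $\overline\cN\setminus Z$. On $\partial\cN$ it has a lower bound independent of $\cN$. At an interior minimum, Lemma 5.1 and (5.1) give $e^{2W}\ge\theta''e^{2v}$, so that $W-U_{\theta''}\ge\frac12\log\theta''$ there. Hence (5.2) holds for $\theta''$. The increment $\theta''-\theta$ is a continuous positive function of $\theta\in[0,1)$. So iteration takes $\theta$ to $1$, and the claim follows.

Finally, fix $0<\theta<1$, and let $\eta>0$ be so small that $\eta|\Delta b|\le(1-\theta)c_0\bar\lambda^2$. By (5.2) for a larger value of $\theta$, the function $W-U_\theta+\eta b$ tends to $+\infty$ at $Z$ and at infinity. So it attains its minimum on $S\setminus Z$. There Lemma 5.1 and (5.1) give $e^{2W}\ge\theta e^{2v}$. Consequently
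\[
W-U_\theta+\eta b\ge\tfrac12\log\theta\qquad\text{on }S\setminus Z.
\]
Evaluate at $p_0$, and let $\eta\to0$ and then $\theta\to1$. We obtain $W(p_0)\ge v(p_0)$, which proves Theorem 2.2.

\section{The proofs of Theorem 1.1 and Corollary 2.3}

\begin{proof}[Proof of Theorem 1.1]
Only the inequality $\le$ needs proof. Take $X=\bP^n$, and bounded open sets $K\subset D''\Subset D'\subset\bC^n$. By polynomial convexity there are polynomials $p_i$ such that $\rho=\frac12\log\sum|p_i|^2$ is $<0$ on $K$ and $>1$ off $D''$. Let $d$ be their largest degree. Include among them small multiples of all monomials of degree $\le d$. Then $\rho$ defines a positively curved metric on $\cO(d)$. Let $\chi$ be smooth and convex, with $\chi(s)=0$ for $s\le0$ and $\chi(s)=s-\frac12$ for $s\ge1$. For positive rational $L,\var$,
\[
\varphi=L\chi(\rho)+\var\rho
\]
defines a positively curved metric on $A=\cO((L+\var)d)$.

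If $g:\bD\to K$ is nonconstant, the pullback of $v+\var\rho$ satisfies $\Delta U\ge e^{2U}$, because $\rho<0$ on $K$. By Ahlfors' lemma it is $\le\log2$ at $0$. So an admissible $P$, viewed as a polynomial on $\bC^n$, satisfies $|P(g)(0)|\le2^q$. By Theorem 2.2 the supremum in Theorem 1.1 is therefore at least $\frac12e^{v+\var\rho}$, evaluated at $f$. This settles the case of a divergent arc.

For a convergent arc let $e^{v'}$ be the Poincar\'e metric of $f^{-1}(D')\subset S$. Form $\bar v$ as in section 3, and let $\omega_0=|f'|^2$ now refer to the Fubini--Study metric. Subtracting a constant from $\bar v$, we have $\Delta\bar v\ge e^{2\bar v}-C\omega_0$. Let $\beta$ be a cutoff function, supported in $D'$ and equal to $1$ near $\overline{D''}$. Over its support $v'-\bar v$ is bounded, with bounded gradient, by the argument preceding (3.1). So $U=\beta v'+(1-\beta)\bar v$ satisfies $\Delta U=e^{2U}$ over $D''$, and elsewhere
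\[
\Delta U\ge e^{2U}-C|f'|\bar\lambda\ge(1-\var)e^{2U}-C_\var\omega_0.
\]
For large $L$, $U+\frac12\log(1-\var)$ is thus a subsolution, and so $v\ge v'+\frac12\log(1-\var)$ at $f$. Letting $\var\to0$, we see that the supremum is at least $\frac12e^{v'}$.

Now $2e^{-v'}$ is the analogue of $r(f)$ for $D'$. As $D'$ shrinks to $K$, it tends to $r(f)$ by Montel's theorem.
\end{proof}

\begin{proof}[Proof of Corollary 2.3]
Let $X$ be projective. Locally in $T$ we may assume $\varphi(f_\xi(0))\ge0$. By Theorem 2.2,
\[
v_{\var A}(f_\xi)+\var\varphi(f_\xi(0))
\]
is a supremum of functions $q^{-1}\log|P(f_\xi)(0)|$, with $P(f_\xi)(0)$ holomorphic in $\xi$. By (3.1) it is locally bounded above. So its upper semicontinuous regularization is plurisubharmonic or $\equiv-\infty$, and differs from it only on a pluripolar set \cite{BT}. Let $\var\downarrow0$ along a sequence. The regularizations decrease, and by (2.2) their limit $\Lambda$ is as required.

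If $X$ is Stein, embed it as a closed submanifold of $\bC^n$. Apply Theorem 1.1 to closed balls $K$ exhausting $\bC^n$. The corresponding functions $2/r(f_\xi)$ decrease to $\lambda(f_\xi)$, and the same argument applies.
\end{proof}

\end{document}
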